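\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\mmse}{mmse}

\begin{document}
\title{The mutual information of a randomly rotated Gaussian channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random vector in $\R^n$ is rotated at random and then observed in Gaussian noise, with a different strength in each coordinate. We determine the mutual information up to an error $o(n)$. For independent coordinates and a Haar rotation the answer is the replica formula conjectured by Takeda, Uda and Kabashima and by Tulino, Caire, Verd\'u and Shamai, which we thus prove for every bounded spectrum and every noise level. The theorem extends to arbitrary signal distributions, and it survives when the Haar rotation is replaced by any superlinear number of Kac collisions. The proof applies a sum rule to conditional covariances.
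\end{abstract}
\maketitle

\section{\bf Introduction}

Compressed sensing, multi-antenna communication and Bayesian regression all ask for the recovery of a signal $X\in\R^n$ from measurements $AX+Z$, where the design $A$ is known and $Z$ is a standard Gaussian vector. The problem is governed by the mutual information between the signal and the measurements. Its derivatives are the errors of the optimal estimator \cite{GSV}, and its singularities are the phase transitions of the problem.

When $X$ and $A$ have independent entries, Tanaka \cite{Tanaka} and Guo and Verd\'u \cite{GV} predicted the mutual information by the replica method. For Gaussian $A$ their formula was proved by Reeves and Pfister \cite{RP} and by Barbier, Dia, Macris and Krzakala \cite{BDMK}. Independent entries, however, force the Marchenko--Pastur spectrum. The standard model with a prescribed spectrum is the \emph{rotationally invariant} design, for which $A^TA=U^T\Lambda U$ with $\Lambda$ diagonal and $U$ Haar distributed. For this model a formula was conjectured by Takeda, Uda and Kabashima \cite{TUK} and by Tulino, Caire, Verd\'u and Shamai \cite{TCVS}. It is the benchmark against which vector approximate message passing is called optimal \cite{RSF}.

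The strongest results on the conjecture that we know of are the following two. Barbier, Macris, Maillard and Krzakala \cite{BMMK} proved it for a class of designs that contain a Gaussian matrix as a factor. Such a factor makes the spectrum freely infinitely divisible, which provides a path for interpolation. It excludes the simplest example, an orthogonal projection. Li, Fan, Sen and Wu \cite{LFSW} allowed a general spectrum, but under a high temperature condition that restricts the spread of the eigenvalues.

Two further questions go beyond the conjecture. One concerns signals with dependent coordinates, for which Reeves \cite{Reeves} proposed that only the information in white noise should matter. The other concerns designs that can be applied quickly. Kac's walk \cite{Kac} is a natural candidate. It can replace a Haar matrix in dimension reduction \cite{JPSSS} and against polynomials of low degree \cite{PSV}, and universality for structured designs is known for regularized least squares \cite{DSL}. These results do not address the mutual information.

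A related problem arises in kinetic theory. Bonetto, Geisinger, Loss and Ried \cite{BGLR} bound the entropy of a Kac system coupled to a reservoir in three steps. They freeze the collision history, which turns the evolution into a rotation followed by a diagonal Gaussian channel. They break this channel into coordinate marginals. Finally they compare the marginals by inequalities of Han and Brascamp--Lieb type \cite{Han,CC}, which apply because of a \emph{sum rule} for second moments, computed one collision at a time. The average over rotations is thereby reduced to a problem about second moments.

The entropy they estimate is essentially our mutual information. Indeed, let $\E|X|^2=n$, let $U$ be Haar distributed and put $\Gamma^2=\Lambda(1+\Lambda)^{-1}$. Given $U$, the entropy of $\Gamma UX+(1-\Gamma^2)^{1/2}Z$ relative to the standard Gaussian is on average $\frac12\log\det(1+\Lambda)$ minus the mutual information. Their argument bounds it by $n^{-1}\tr\Gamma^2$ times the relative entropy of $X$. We shall see that a sum rule for the \emph{conditional} second moments, again computed from a single collision, gives its exact value.

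\section{\bf Results}

Fix $K,L\ge1$. The letter $C$ denotes constants that depend only on $K$ and $L$. Let $X\in\R^n$ have any law $\pi$ with $|X|^2\le Kn$. Let $\Lambda$ be diagonal, with entries $\lambda_i\in[0,L]$ and empirical distribution $\mu$. We observe
\[
Y=\Lambda^{1/2}UX+Z,
\]
where $U$ is a random orthogonal matrix known to the observer, and $X,U,Z$ are independent. With $D$ the relative entropy, the signal enters the answer through
\[
g_x(t)=\frac1nD\big(\mathrm{Law}(\sqrt t\,x+Z)\,\big\|\,\mathrm{Law}(\sqrt t\,X+Z)\big),\qquad
g(t)=\E g_X(t)=\frac1nI(X;\sqrt t\,X+Z).
\]
The spectrum enters through
\[
\psi_\mu(t)=\sup_{\gamma>0}\frac12\int\log\frac{\lambda+\gamma}{t+\gamma}\,\mu(d\lambda),\qquad
\cR(f,\mu)=\min_{0\le t\le L}\{f(t)+\psi_\mu(t)\}.
\]

\begin{theorem}\label{thm:haar}
If $U$ is Haar distributed on $O(n)$, then
\[
\Big|\frac1nI(X;Y\mid U)-\E\,\cR(g_X,\mu)\Big|\le Cn^{-1/20}.
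\]
\end{theorem}

A \emph{Kac collision} is a rotation by a uniform angle in a uniformly chosen coordinate plane. Let $Q_k$ be the product of $k$ independent collisions, let $\Pi$ be an independent uniform permutation matrix, and put $U_k=Q_k\Pi$.

\begin{theorem}\label{thm:kac}
For every $\eta>0$ there are $\tau$ and $n_0$, depending only on $\eta,K,L$, such that for $n\ge n_0$, $k\ge\tau n$ and $U=U_k$,
\[
\Big|\frac1nI(X;Y\mid U)-\E\,\cR(g_X,\mu)\Big|\le\eta .
\]
\end{theorem}

For independent coordinates we obtain the conjecture. In that case $g(t)=I(X_1;\sqrt tX_1+Z_1)$, and $\mmse(t)=2g'(t)$ is the error of the scalar channel.

\begin{corollary}\label{cor:replica}
Let $X_1,X_2,\dots$ be i.i.d.\ with $\E X_1^2<\infty$. Let the empirical distributions of $\Lambda$ converge weakly to a measure $\mu$ on $[0,L]$. Let $U$ be Haar distributed, or let $U=Q_k$ with $k/n\to\infty$. Then
\[
\lim_{n\to\infty}\frac1nI(X;Y\mid U)=\min_{0\le t\le L}\{g(t)+\psi_\mu(t)\}.
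\]
If the minimizer $t_*$ is unique, then $\mathcal E_n=n^{-1}\E|X-\E[X\mid Y,U]|^2$ satisfies $\liminf\mathcal E_n\ge\mmse(t_*)$. If in addition $U$ is Haar distributed, $X_1$ is bounded and $\mu$ is not a point mass, then $\mathcal E_n\to\mmse(t_*)$.
\end{corollary}

\begin{remark}
1. The conjecture is usually written with the $R$-transform, defined by $R_\mu(-z)=1/z-\gamma$ when $z=\int(\lambda+\gamma)^{-1}d\mu$. For $\gamma>0$ and $t=R_\mu(-z)$ one has
\[
g(t)+\psi_\mu(t)=g(t)-\frac{tz}2+\frac12\int_0^zR_\mu(-w)\,dw ,
\]
which is the replica potential. Its stationarity equations are $z=\mmse(t)$ and $t=R_\mu(-z)$.

2. These are also the fixed point equations of vector approximate message passing \cite{RSF}. By the corollary, that algorithm is asymptotically optimal among all estimators whenever its state evolution converges to a unique minimizer $t_*$.

3. In Theorem \ref{thm:haar} the expectation stands outside the minimum. This accounts for mixtures, whose components may have different minimizers.

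4. Theorem \ref{thm:kac} does not follow from mixing in total variation, which takes of order $n^2$ collisions \cite{Liu,Jiang}. We have not optimized the exponent $1/20$, and our method does not treat subsampled Fourier or Hadamard matrices.
\end{remark}

We borrow the adaptive choice of an interpolation path from Barbier and Macris \cite{BM} and the Hamilton--Jacobi point of view from Mourrat \cite{Mourrat}. Our sum rule is an identity of Schwinger--Dyson type, compare \cite{CGM}. The new points are its use for posterior covariances, a layering of the spectrum that makes the resulting Hamiltonian concave, and an $H$-theorem that yields the sum rule away from equilibrium. Unlike \cite{BGLR}, we do not need hypercontractivity, and we use the Brascamp--Lieb inequality only for orthonormal frames.

Section \ref{sec:rep} writes the information as an integral over marginals. Section \ref{sec:fluc} reduces an arbitrary signal to signals whose information density is concentrated. Section \ref{sec:key} contains the main estimate and the proof of Theorem \ref{thm:haar}, given the sum rule, which is proved in Section \ref{sec:sum}. Kac collisions are treated in Section \ref{sec:kac}. The appendices contain the Gaussian calculus and the proof of Corollary \ref{cor:replica}.

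\section{\bf The representation formula}\label{sec:rep}

For a positive semidefinite matrix $M$, the information density $\log\frac{p(y|X)}{p(y)}$ of the observation $y=M^{1/2}X+Z$ is
\begin{equation}\label{eq:density}
\imath_M=-\log\int\exp\Big(\langle Z,M^{1/2}w\rangle-\tfrac12\langle w,Mw\rangle\Big)\pi(dx'),\qquad w=x'-X .
\end{equation}
Put $D_x(M)=\E[\imath_M\mid X=x]\ge0$ and $I(M)=\E D_X(M)$, so that $g_x(t)=D_x(t)/n$. Here and below, scalars stand for multiples of the identity. Two independent observations with matrices $M$ and $M'$ are equivalent to one with $M+M'$. Write $\Sigma$ for the conditional covariance of $X$ given the observation, $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{lem:calc}
The function $I$ is smooth for $M>0$, and for symmetric $\Delta$,
\begin{equation}\label{eq:der}
I'(M)[\Delta]=\tfrac12\E\tr(\Sigma\Delta),\qquad I''(M)[\Delta,\Delta]=-\tfrac12\E\tr(\Sigma\Delta\Sigma\Delta).
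\end{equation}
For $M,M'\ge0$ and $|x|^2\le Kn$,
\begin{equation}\label{eq:lip}
|D_x(M)-D_x(M')|\le2Kn\|M-M'\| .
\end{equation}
If $M,M'\ge\eps>0$ and $1\le p\le3$, then
\begin{equation}\label{eq:trace}
\|D_X(M)-D_X(M')\|_{L^2}\le\frac C\eps\|M-M'\|_1,\qquad
|I^{(p)}(M)[\Delta_1,\dots,\Delta_p]|\le\frac C{\eps^p}\prod_a\|\Delta_a\|_1 .
\end{equation}
\end{lemma}

The formulas \eqref{eq:der} are known \cite{GSV,PP}. The lemma is proved in Appendix \ref{app:calc}.

Call $U$ \emph{exchangeable} if its law is invariant under left multiplication by permutation matrices. The Haar matrix is exchangeable. So is $U_k$, because the law of $Q_k$ is invariant under conjugation by permutations. For exchangeable $U$ put $V=UX$ and
\[
\cI(J)=\E\,I(U^TJU)=I(X;J^{1/2}V+Z\mid U).
\]
This function is invariant under conjugation of $J$ by permutations. It satisfies \eqref{eq:der} and the second bound in \eqref{eq:trace}, where from now on $\Sigma$ is the covariance of $V$ given $U$ and $J^{1/2}V+Z$.

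For $J=\operatorname{diag}(\nu_1,\dots,\nu_n)$ write $m_i=\E\Sigma_{ii}$. Exchangeability gives $\E V_i^2\le K$. Estimating $V_i$ linearly from the $i$th observation, we get
\begin{equation}\label{eq:apriori}
m_i\le\frac1{\nu_i+1/K},\qquad\text{and also}\qquad \tr\Sigma\le Kn\ \text{ a.s.}
\end{equation}
In particular $|\cI(J)-\cI(J')|\le\frac K2\|J-J'\|_1$ for diagonal $J,J'$.

We now cut the channel into marginals. Let $P_s$ be the projection onto the coordinates in $T_s=\{i:\lambda_i>s\}$, let $\alpha_s=|T_s|/n$, and set
\[
J(s,t)=t+\int_0^sP_r\,dr=t+\min(\Lambda,s),\qquad F(s,t)=\frac1n\cI(J(s,t)).
\]
We want $F(L,0)$. Since white noise is rotation invariant, $F(0,t)=g(t)$. With
\[
\xi=\frac1n\tr(P_s\Sigma),\qquad \bar m=\frac1n\sum_jm_j ,
\]
formula \eqref{eq:der} gives, for $t>0$ and $s\notin\{\lambda_i\}$,
\begin{equation}\label{eq:Fder}
2\partial_sF=\E\xi\in[0,K],\qquad2\partial_tF=\bar m\in[0,K],\qquad\partial_t\bar m=-\frac1n\E\tr\Sigma^2 .
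\end{equation}
The chain rule yields the following.

\begin{theorem}[Representation formula]\label{thm:rep}
Let $t:[0,L]\to(0,\infty)$ be Lipschitz, with $t'=-v$. Then
\[
2F(L,t(L))=2g(t(0))+\int_0^L\big(\E\xi-v\bar m\big)\,ds ,
\]
where $\xi$ and $\bar m$ are evaluated at $J(s,t(s))$.
\end{theorem}

\section{\bf The fluctuation estimate}\label{sec:fluc}

To express $\E\xi$ through $\bar m$ we shall need the quantity
\[
\omega(U,J)=\frac1n\E\big|\imath_{U^TJU}-\E\,\imath_{U^TJU}\big|
\]
to be small. This fails for some signals, but it becomes true after revealing $o(n)$ bits about $X$. The device is a form of information spectrum slicing \cite{HanBook}. We write $\Ent$ for the Shannon entropy.

\begin{theorem}[Slicing]\label{thm:slice}
Let $0<\eps,\delta\le\frac12$ and $\kappa\ge1$. Let $\mathcal C$ be a family of pairs $(U,J)$ with $\eps\le J\le2L+2$. Assume that each $U$ is a product of at most $\kappa n$ independent orthogonal matrices, each differing from the identity by rank at most $2$. Assume also that $\mathcal C$ has $N$ members such that every $(U,J)\in\mathcal C$ can be coupled with one of them, $(U',J')$, with
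\[
\E\|U^TJU-U'^TJ'U'\|_1\le\delta n .
\]
Then there is a finitely valued $\zeta=\zeta(X)$ with $\Ent\zeta\le C(N+\delta^{-1})\log(1/\delta)$ and the following property. Let $p_\ell=\mathbb P(\zeta=\ell)>0$ and $h_\ell=n^{-1}\log(1/p_\ell)$. Let a superscript $\ell$ refer to the signal $X$ conditioned on $\zeta=\ell$. Then
\begin{align}
\sup_{\mathcal C}\omega^\ell(U,J)&\le C\eps^{-1}\big(\delta+\sqrt{\kappa/n}\big)+4h_\ell,\label{eq:slice1}\\
\sup_{0\le t\le L}|g_x(t)-g^\ell(t)|&\le C\delta+2h_\ell\qquad\text{if }\zeta(x)=\ell .\label{eq:slice2}
\end{align}
\end{theorem}

\begin{proof}
For a pair $(U,J)$ put $\bar D_x=n^{-1}\E D_x(U^TJU)$. By \eqref{eq:lip}, $\bar D_x$ and $g_x(t)$ lie in $[0,C]$. Let $\zeta(x)$ record $\lfloor\bar D_x/\delta\rfloor$ for the $N$ distinguished pairs, and $\lfloor g_x(t)/\delta\rfloor$ for $t\in\delta\mathbb Z\cap[0,L]$. Counting the values of $\zeta$ gives the bound on its entropy.

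For any channel with output $y$, Bayes' rule shows that on $\{\zeta=\ell\}$
\[
\imath-\imath^\ell=\log\frac{\mathbb P(\zeta=\ell\mid U,y)}{p_\ell}\le nh_\ell .
\]
The conditional mean of this difference is a relative entropy, hence nonnegative. Therefore
\begin{equation}\label{eq:bayes}
\E^\ell|\imath-\imath^\ell|\le2nh_\ell .
\end{equation}
By \eqref{eq:lip}, $g_x(t)$ varies by at most $C\delta$ on $\{\zeta=\ell\}$ for every $t\le L$. Together with \eqref{eq:bayes} this gives \eqref{eq:slice2}.

For the distinguished pairs, \eqref{eq:bayes} gives $\E^\ell|\bar D^\ell_X-\E^\ell\bar D^\ell_X|\le\delta+4h_\ell$. By \eqref{eq:trace}, applied to the conditioned signal, the same bound holds on all of $\mathcal C$ with $C\delta/\eps$ in place of $\delta$.

It remains to bound the fluctuations given $X$. The $Z$-gradient of \eqref{eq:density} has squared length at most $Cn$. By the Gaussian Poincar\'e inequality, the variance in $Z$ is at most $Cn$. Resampling one factor of $U$ changes $U^TJU$ by a matrix of rank at most $8$ and bounded norm. By \eqref{eq:trace} and the Efron--Stein inequality,
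\[
\E^\ell\operatorname{Var}\big(D^\ell_X(U^TJU)\mid X\big)\le C\kappa n/\eps^2 .
\]
Adding the three contributions proves \eqref{eq:slice1}.
\end{proof}

Conditioning on $\zeta$ changes the mutual information by at most $\Ent\zeta$, and $\sum p_\ell h_\ell=\Ent\zeta/n$. Hence \eqref{eq:slice2} implies
\begin{equation}\label{eq:reduce}
\Big|\frac{\cI(\Lambda)}n-\E\,\cR(g_X,\mu)\Big|\le\sum_\ell p_\ell\Big|\frac{\cI^\ell(\Lambda)}n-\cR(g^\ell,\mu)\Big|+C\delta+\frac{3\Ent\zeta}n .
\end{equation}

\section{\bf The key information bound}\label{sec:key}

For diagonal $J>0$ define
\begin{equation}\label{eq:defect}
d_{ij}=m_j-m_i-(\nu_i-\nu_j)\,\E\big[\Sigma_{ii}\Sigma_{jj}+\Sigma_{ij}^2\big].
\end{equation}
Given $0<\eps\le1$, put
\[
\omega=\sup_{s\ge0,\ \eps\le t\le L+2}\omega(U,J(s,t)),\qquad
\cD=\int_0^L\!\!\int_\eps^{L+2}\frac1{n^2}\sum_{i,j}|d_{ij}|\,dt\,ds ,
\]
where $d_{ij}$ is evaluated at $J(s,t)$.

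\begin{theorem}[Information bound]\label{thm:key}
For every exchangeable $U$,
\[
\Big|\frac1n\cI(\Lambda)-\cR(g,\mu)\Big|\le C\eps+\frac C\eps\Big(\sqrt\omega+\frac1n+\cD\Big).
\]
\end{theorem}

The term $\cD$ is removed by the next theorem, whose proof is given in Section \ref{sec:sum}.

\begin{theorem}[The sum rule]\label{thm:sum}
If $U$ is Haar distributed, then $d_{ij}=0$ for all $i,j$, every diagonal $J>0$ and every signal.
\end{theorem}

The proof of Theorem \ref{thm:key} uses two lemmas. The first is elementary and is proved in Appendix \ref{app:var}. For a probability measure $\mu$ on $[0,L]$ with mean $\bar\lambda$, put
\[
t_\mu(\gamma)=\Big(\int\frac{\mu(d\lambda)}{\lambda+\gamma}\Big)^{-1}-\gamma .
\]
Let $\tilde\psi_\mu\le\psi_\mu$ be the supremum restricted to $\gamma\ge1/K$.

\begin{lemma}\label{lem:var}
Suppose that $0\le2g'(t)\le1/(t+1/K)$, as is guaranteed by \eqref{eq:apriori}. Then $\tilde\psi_\mu=\psi_\mu$ for $t\ge t_\mu(1/K)$. Moreover, both $g+\psi_\mu$ and $g+\tilde\psi_\mu$ attain their minimum in $[t_\mu(1/K),\bar\lambda]$. In particular $\mu\mapsto\cR(g,\mu)$ is $K/2$-Lipschitz in the Wasserstein distance $W_1$.
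\end{lemma}

The second lemma closes the representation formula. Put
\[
b_j=(s-\lambda_j)_+,\qquad G_s(y)=\frac1n\sum_j\frac y{1-b_jy}\quad\Big(0\le y<\frac1{\max_j b_j}\Big),\qquad H(s,z)=\alpha_sG_s^{-1}(z).
\]
The function $G_s$ is a convex bijection onto $[0,\infty)$ with $G_s'\ge1$. Hence $H(s,\cdot)$ is \emph{concave} and $0\le\partial_zH\le1$. This concavity is the reason for raising the largest eigenvalues together in $J(s,t)$.

\begin{lemma}\label{lem:close}
Let $r(s,t)=|\E\xi-H(s,\bar m)|$. Then
\[
B:=\int_0^L\!\!\int_\eps^{L+2}r\,dt\,ds\le C\big(\sqrt\omega+n^{-1}+\cD\big).
\]
\end{lemma}

\begin{proof}
If $\alpha_s=0$ then $r=0$. Otherwise let $y=\E\xi/\alpha_s$ be the mean of $m_i$ over $T_s$. For $i\in T_s$ we have $\nu_i-\nu_j=b_j$. Summing \eqref{eq:defect} over $i\in T_s$ gives
\[
\alpha_s\big[(1-b_jy)m_j-y\big]=b_j\E\big[(\xi-\E\xi)\Sigma_{jj}\big]+\frac{b_j}n\sum_{i\in T_s}\E\Sigma_{ij}^2+\frac1n\sum_{i\in T_s}d_{ij}.
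\]
By \eqref{eq:apriori}, $1-b_jy\ge1/(1+KL)$. Divide by $1-b_jy$, average over $j$, and use $\tr\Sigma\le Kn$ and $G_s'\ge1$. The result is
\begin{equation}\label{eq:r}
r\le\alpha_s|\bar m-G_s(y)|\le C\Big(\E|\xi-\E\xi|+\frac1{n^2}\E\tr\Sigma^2+\frac1{n^2}\sum_{i,j}|d_{ij}|\Big).
\end{equation}
By \eqref{eq:Fder}, the integral of $n^{-2}\E\tr\Sigma^2$ in $t$ is at most $K/n$.

For the first term fix $t$ and $\sigma>0$. Realize the observation with matrix $J(s+\sigma,t)$ as the one with $J(s,t)$ together with an independent one with matrix
\[
\Delta=J(s+\sigma,t)-J(s,t)\le\sigma P_s .
\]
Let $\imath^-$ be the information density of the first observation and $\imath^+$ that of the pair. Let $\Theta$ be the conditional expectation of $(\imath^+-\imath^-)/n$ given $U$ and the first observation. Then $n\Theta$ is the information in the second observation when $V$ has its posterior law. Since Gaussians maximize entropy,
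\[
\Theta\le\frac1{2n}\tr(\Delta\Sigma)\le\frac\sigma2\,\xi .
\]
Also $\E|\Theta-\E\Theta|\le2\omega$ and $\E\Theta=F(s+\sigma,t)-F(s,t)$. Consequently
\[
\frac\sigma2\E|\xi-\E\xi|\le2\omega+2\big[\sigma\partial_sF(s,t)-F(s+\sigma,t)+F(s,t)\big].
\]
As $F(\cdot,t)$ is constant for $s\ge L$, the integral of the bracket over $[0,L]$ equals
\[
\int_0^\sigma\big(F(s,t)-F(0,t)\big)\,ds\le K\sigma^2/4 .
\]
Thus $\int_0^L\E|\xi-\E\xi|\,ds\le4L\omega/\sigma+K\sigma$. Optimizing over $\sigma$ and inserting in \eqref{eq:r} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
We first claim that for $z>0$
\begin{equation}\label{eq:Phi}
\Phi(z):=\int_0^LH(s,z)\,ds=\max_{\gamma>-\min\lambda_j}\Big\{\int\log\big(z(\lambda+\gamma)\big)\,\mu(d\lambda)-\gamma z+1\Big\}.
\end{equation}
Replace $\Lambda$ by $\min(\Lambda,s)$ on the right. The maximizer $\gamma_s$ then solves $G_s(1/(s+\gamma_s))=z$. So the derivative of the maximum in $s$ is $\alpha_s/(s+\gamma_s)=H(s,z)$. At $s=0$ the maximum is $0$, and the claim follows.

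We apply Theorem \ref{thm:rep} to paths with $0\le v\le1$ and $t(L)=t_1\in[\eps,2\eps]$. They stay in $[\eps,L+2]$. Put $t_0=\int_0^Lv\,ds\in[0,L]$, so that $t(0)=t_0+t_1$. By \eqref{eq:Fder},
\begin{equation}\label{eq:path}
\Big|2F(L,0)-2g(t_0)-\int_0^L\big(H(s,\bar m)-v\bar m\big)ds\Big|\le C\eps+\int_0^Lr(s,t(s))\,ds .
\end{equation}

\emph{Upper bound.} Fix $\gamma\ge1/K$, put $z=\int(\lambda+\gamma)^{-1}d\mu$, and choose $v(s)=\partial_zH(s,z)$. By \eqref{eq:Phi}, $t_0=\Phi'(z)=1/z-\gamma=t_\mu(\gamma)$. By concavity, the integral on the left of \eqref{eq:path} is at most
\[
\Phi(z)-t_0z=\int\log\frac{\lambda+\gamma}{t_0+\gamma}\,d\mu\le2\psi_\mu(t_0).
\]
The paths for different $t_1$ are translates of each other. Hence the last term of \eqref{eq:path} has mean at most $B/\eps$ over $t_1\in[\eps,2\eps]$. We conclude that
\[
F(L,0)\le g(t_0)+\psi_\mu(t_0)+C\eps+B/\eps .
\]
The function $t_\mu$ is continuous and tends to $\bar\lambda$ at infinity, so the values $t_0$ are dense in $[t_\mu(1/K),\bar\lambda]$. On this interval $\psi_\mu=\tilde\psi_\mu$ is continuous. Lemma \ref{lem:var} now gives the upper bound.

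\emph{Lower bound.} Let $t(s)$ solve
\[
t'(s)=-\partial_zH\big(s,\bar m(s,t(s))\big),\qquad t(L)=t_1 .
\]
For fixed $n$ the right side is bounded, piecewise continuous in $s$ and Lipschitz in $t\ge\eps$, so there is a unique solution. By concavity, $H(s,\bar m)-v\bar m\ge H(s,z)-vz$ for every $z>0$. Take $z=1/(t_0+\gamma)$ with any $\gamma>0$ and use \eqref{eq:Phi}. The integral on the left of \eqref{eq:path} is then at least
\[
\Phi(z)-t_0z\ge\int\log\frac{\lambda+\gamma}{t_0+\gamma}\,d\mu ,
\]
and hence at least $2\psi_\mu(t_0)$.

Since $\bar m$ is nonincreasing in $t$ and $H$ is concave, $\partial_zH(s,\bar m(s,t))$ is nondecreasing in $t$. Solutions therefore move apart as $s$ decreases, that is, the map $t_1\mapsto t(s)$ does not decrease distances. So the last term of \eqref{eq:path} again has mean at most $B/\eps$. This gives $F(L,0)\ge\cR(g,\mu)-C\eps-B/\eps$. Lemma \ref{lem:close} completes the proof.
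\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haar}]
We may assume that $n$ is large. A Haar matrix is a product of $n$ independent factors, each a reflection or the identity \cite{DS}. Apply Theorem \ref{thm:slice} to the pairs $(U,J(s,t))$ with $\eps\le t\le L+2$, taking
\[
\kappa=1,\qquad\delta=n^{-1/4},\qquad\eps=n^{-1/20}.
\]
A grid in $(s,t)$ gives $N\le C\delta^{-2}$, whence $\Ent\zeta/n\le C\delta$. By \eqref{eq:slice1} and Jensen's inequality,
\[
\sum_\ell p_\ell\sqrt{\omega^\ell}\le C(\delta/\eps)^{1/2}=Cn^{-1/10}.
\]
Apply Theorems \ref{thm:key} and \ref{thm:sum} to each conditioned signal and insert the result in \eqref{eq:reduce}.
\end{proof}

\section{\bf The sum rule. Proof of Theorem \ref{thm:sum}}\label{sec:sum}

We compute the effect of one collision, for any exchangeable $U$. Let $i\ne j$ with $b=\nu_i-\nu_j\ge0$. Put
\[
J_-=J-be_ie_i^T,\qquad u_\theta=\cos\theta\,e_i+\sin\theta\,e_j .
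\]
Conjugation by a rotation in the $(i,j)$ plane turns $J$ into $J_\theta=J_-+bu_\theta u_\theta^T$. Define
\[
\phi_{ij}(\theta)=\tfrac12\big(\cI(J_\theta)+\cI(J_{-\theta})\big)-\cI(J).
\]
The first two derivatives of $J_\theta$ at $\theta=0$ are $b(e_ie_j^T+e_je_i^T)$ and $2b(e_je_j^T-e_ie_i^T)$. Hence \eqref{eq:der} gives
\begin{equation}\label{eq:phi2}
\phi_{ij}''(0)=b(m_j-m_i)-b^2\,\E\big[\Sigma_{ii}\Sigma_{jj}+\Sigma_{ij}^2\big]=b\,d_{ij}.
\end{equation}
If $U$ is Haar distributed, then $\cI$ is invariant under all orthogonal conjugations and $\phi_{ij}\equiv0$. So $d_{ij}=0$ if $b>0$. If $b=0$, then $m_i=m_j$ by exchangeability, and again $d_{ij}=0$. Since $d_{ji}=-d_{ij}$, the theorem follows.\qed

\section{\bf Kac collisions}\label{sec:kac}

After finitely many collisions $\phi_{ij}$ does not vanish. We show that it is almost nonnegative. Its average is the information produced by one collision, and the total production is $O(n)$. So $\phi_{ij}$ must be small most of the time.

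In the notation of Section \ref{sec:sum}, let $J_+=J+be_je_j^T$ and
\[
c_{ij}=2\cI(J)-\cI(J_-)-\cI(J_+),\qquad\bar\phi_{ij}=\frac1{2\pi}\int_{-\pi}^\pi\phi_{ij}(\theta)\,d\theta .
\]
Both are extended symmetrically in $i,j$. The constants $C_\eps$ depend on $\eps,K,L$.

\begin{lemma}\label{lem:H}
For exchangeable $U$ and diagonal $J\ge0$ we have $c_{ij}\ge0$ and $\phi_{ij}\ge-c_{ij}/2$. If $\eps\le J\le2L+2$, then
\[
|d_{ij}|\le C_\eps(\bar\phi_{ij}+c_{ij})^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $W=\sqrt b\,(V_ie_i+V_je_j)+Z'$, with $Z'$ an independent standard Gaussian vector in the $(i,j)$ plane. Let $\mathsf h$ denote differential entropy conditional on $U$ and on the observation with matrix $J_-$. With $\mathsf h_0=\frac12\log(2\pi e)$,
\[
\cI(J_\theta)-\cI(J_-)=\mathsf h(u_\theta\cdot W)-\mathsf h_0,\qquad\cI(J_+)-\cI(J_-)=\mathsf h(W)-2\mathsf h_0 .
\]
The projections onto $u_\theta$ and $u_{\theta+\pi/2}$ add up to the identity of the plane. The corresponding Brascamp--Lieb inequality is subadditivity,
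\[
\mathsf h(u_\theta\cdot W)+\mathsf h(u_{\theta+\pi/2}\cdot W)\ge\mathsf h(W).
\]
Exchanging $i$ and $j$ fixes $J_-$ and maps $u_{\theta+\pi/2}$ to $u_{-\theta}$. Thus
\[
\cI(J_\theta)+\cI(J_{-\theta})\ge\cI(J_-)+\cI(J_+),
\]
which says that $\phi_{ij}\ge-c_{ij}/2$. Taking $\theta=0$ gives $c_{ij}\ge0$.

Put $q=\bar\phi_{ij}+c_{ij}\ge0$. As $\phi_{ij}+c_{ij}/2\ge0$, we have $|\int_{-\beta}^\beta\phi_{ij}|\le2\pi q$ for $0<\beta\le1$. The function $\phi_{ij}$ is even and vanishes at $0$. By \eqref{eq:trace}, its second and third derivatives are bounded by $C_\eps$. Taylor's formula gives $|\phi_{ij}''(0)|\le C_\eps(q\beta^{-3}+\beta)$, and therefore $|\phi_{ij}''(0)|\le C_\eps q^{1/4}$.

Finally, $m_j-m_i$ vanishes at $J_-$ by exchangeability, so \eqref{eq:trace} gives $|d_{ij}|\le C_\eps b$. By \eqref{eq:phi2}, $d_{ij}^2\le C_\eps|\phi_{ij}''(0)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kac}]
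We take $\tau$ to be an integer. It suffices to treat $k=\tau n$. Indeed, for larger $k$, exchangeability shows that $U_k$ has the law of $U'_{\tau n}U_{k-\tau n}$ with independent factors. Conditioning on the second factor only rotates the signal, and this does not change the law of $g_X$.

Write $\cI_k$ for the function $\cI$ associated with $U_k$. Fix $0<\eps\le\frac12$ and $\tau$. Below, $o(1)$ refers to $n\to\infty$ and is uniform in the signal, the spectrum, $k$, $s$ and $t$.

\emph{Step 1: the errors $c_{ij}$.} Round the $\lambda_i$ down to multiples of $\eps$, leaving $q=\lfloor L/\eps\rfloor+1$ possible levels. One level occurs at least $n/q$ times. Let $w=\lfloor\sqrt n\rfloor$. Move between $1$ and $w$ entries from this level to each of the others. This produces a family $\mathcal B$ of $w^{q-1}$ diagonal matrices, one for each choice of multiplicities. By \eqref{eq:apriori} and Lemma \ref{lem:var}, replacing $\Lambda$ by a member of $\mathcal B$ changes $\cI_k(\Lambda)/n$ and $\cR(g,\mu)$ by at most $C\eps+o(1)$.

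Fix $k,s,t$ and two distinct levels. The value $\cI_k(J(s,t))$ depends on the member of $\mathcal B$ only through its multiplicities. If $i,j$ carry the two levels, then $-c_{ij}$ is the second difference of this value in the direction that moves one entry from one level to the other. Thus $c_{ij}\ge0$ is Han's concavity \cite{Han}, and we exploit it as in the pinning argument of \cite{Montanari}.

The first differences are bounded by $KL/2$. Hence the $c_{ij}$ along any line in this direction add up to at most $KL$. The family $\mathcal B$ is covered by $2w^{q-2}$ such lines. Also $c_{ij}=0$ when $i,j$ carry the same level. With $\Av$ denoting the mean over $\mathcal B$ and over pairs $i<j$, we get
\begin{equation}\label{eq:c}
\Av c_{ij}\le q^2KL/w=o(1).
\end{equation}

\emph{Step 2: the $H$-theorem.} Let $\bar F_k(s,t)$ be the mean of $\cI_k(J(s,t))/n$ over $\mathcal B$. The matrix $U_{k+1}$ arises from $U_k$ by one more collision. So Lemma \ref{lem:H} and \eqref{eq:c} give
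\begin{equation}\label{eq:Hthm}
n\big(\bar F_{k+1}-\bar F_k\big)=\Av\bar\phi_{ij}\ge-o(1).
\end{equation}
For $t\le L+2$ we have $0\le\bar F_k\le C$. Sum the identity in \eqref{eq:Hthm} over either of the blocks $0\le k<\tau n$ and $\tau n\le k<2\tau n$. The mean of $\Av(\bar\phi_{ij}+c_{ij})$ over the block is then at most $C/\tau+o(1)$. By Lemma \ref{lem:H} and Jensen's inequality, the mean of $\cD$ over the block and over $\mathcal B$ is at most $C_\eps\tau^{-1/8}+o(1)$.

Let $\mathcal C$ consist of the pairs $(U_k,J(s,t))$ with $k\le2\tau n$, $\eps\le t\le L+2$ and spectrum in $\mathcal B$. Put $\omega=\sup_{\mathcal C}\omega(U,J)$. By Theorem \ref{thm:key}, the mean of $\bar F_k(L,0)$ over either block differs from $\cR(g,\mu)$ by at most $C\eps+C_\eps(\tau^{-1/8}+\sqrt\omega)+o(1)$. By \eqref{eq:Hthm}, $\bar F_{\tau n}(L,0)$ is at least the first mean and at most the second, up to $o(1)$. Hence, for every signal,
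\begin{equation}\label{eq:kacone}
\Big|\frac1n\cI_{\tau n}(\Lambda)-\cR(g,\mu)\Big|\le C\eps+C_\eps\big(\tau^{-1/8}+\sqrt\omega\big)+o(1).
\end{equation}

\emph{Step 3: slicing.} A uniform permutation is a product of $n-1$ independent factors, each a transposition or the identity. So Theorem \ref{thm:slice} applies to $\mathcal C$ with $\kappa=2\tau+1$. One more collision changes $U^TJU$ by at most $C$ in trace norm, and two members of $\mathcal B$ differ by $o(n)$ in trace norm. For fixed $\delta$ and large $n$, a grid in $(k/n,s,t)$ therefore gives an $N$ that is bounded in $n$.

Thus $\Ent\zeta/n=o(1)$ and $\sum p_\ell\sqrt{\omega^\ell}\le C_\eps\sqrt\delta+o(1)$. Insert \eqref{eq:kacone} for the conditioned signals into \eqref{eq:reduce}. The total error is at most
\[
C\eps+C_\eps\big(\tau^{-1/8}+\sqrt\delta\big)+o(1).
\]
Choose first $\eps$, then $\tau$ and $\delta$, and finally $n_0$.
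\end{proof}

\appendix
\section{\bf Proof of Lemma \ref{lem:calc}}\label{app:calc}

Let $x^1,x^2,\dots$ be independent samples from the posterior, and denote their average by $\langle\cdot\rangle$. Put $w^a=x^a-X$ and $C_{ab}=w^a\cdot\Delta w^b$. The exponent in \eqref{eq:density} is a Gaussian process in $w$ with covariance $w\cdot Mw'$, minus half its variance. Gaussian integration by parts in $Z$, at fixed $X=x$, gives
\[
D_x'(M)[\Delta]=\tfrac12\E_Z\langle C_{12}\rangle .
\]
In the same way, for a bounded function $f$ of $w^1,\dots,w^r$, the derivative of $\E_Z\langle f\rangle$ in the direction $\Delta$ is
\begin{equation}\label{eq:ibp}
\E_Z\Big\langle f\Big(\sum_{a<b\le r}C_{ab}-r\sum_{a\le r}C_{a,r+1}+\frac{r(r+1)}2C_{r+1,r+2}\Big)\Big\rangle .
\end{equation}
Since $|C_{12}|\le4Kn\|\Delta\|$, we obtain \eqref{eq:lip}, first for positive definite matrices and then by continuity.

Given the observation, $X$ is one more sample from the posterior. So $\E\langle C_{12}\rangle=\E\tr(\Sigma\Delta)$. Let $e=X-\langle x^1\rangle$, $A_1=\E\tr(\Sigma\Delta\Sigma\Delta)$ and $A_2=\E(e\cdot\Delta e)^2$. Centering all samples at the posterior mean, we find
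\[
\E\langle C_{12}^2\rangle=3A_1+A_2,\qquad\E\langle C_{12}C_{13}\rangle=A_1+A_2,\qquad\E\langle C_{12}C_{34}\rangle=A_2 .
\]
By \eqref{eq:ibp} with $r=2$,
\[
2I''(M)[\Delta,\Delta]=(3A_1+A_2)-4(A_1+A_2)+3A_2=-A_1 .
\]
This proves \eqref{eq:der}.

Now let $M\ge\eps$, and let $y$ be the observation. Both $X-M^{-1/2}y$ and $x^a-M^{-1/2}y$ have the law $N(0,M^{-1})$. So $\|v\cdot w^a\|_{L^6}\le C\eps^{-1/2}$ for every unit vector $v$. Diagonalizing $\Delta$ gives $\|C_{ab}\|_{L^3}\le C\|\Delta\|_1/\eps$. Integrating $D_X'$ along the segment from $M$ to $M'$ yields the first bound in \eqref{eq:trace}. The second follows from \eqref{eq:ibp} and H\"older's inequality.\qed

\section{\bf Proofs of Lemma \ref{lem:var} and Corollary \ref{cor:replica}}\label{app:var}

\begin{proof}[Proof of Lemma \ref{lem:var}]
Put $t_K=t_\mu(1/K)$, which lies in $[0,\bar\lambda]$ by Jensen's inequality. In the variable $u=1/(t+\gamma)$, the integral defining $\psi_\mu$ is $\int\log(1+u(\lambda-t))\,d\mu$. It is concave in $u$, and its derivative has the sign of $t_\mu(\gamma)-t$. Hence $\tilde\psi_\mu=\psi_\mu$ for $t\ge t_K$, and at $t=t_K$ the supremum is attained at $\gamma=1/K$. For $t<t_K$, the choice $\gamma=1/K$ gives
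\[
g(t)+\tilde\psi_\mu(t)\ge g(t)+\frac12\log\frac{t_K+1/K}{t+1/K}+\psi_\mu(t_K)\ge g(t_K)+\psi_\mu(t_K).
\]
For $t\ge\bar\lambda$, Jensen's inequality gives $\psi_\mu=\tilde\psi_\mu=0$, and $g$ is nondecreasing. The Lipschitz bound holds because $\frac12\log(\lambda+\gamma)$ is $K/2$-Lipschitz in $\lambda$ for $\gamma\ge1/K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:replica}]
Since $X$ has i.i.d.\ coordinates, $Q_k$ and $Q_k\Pi$ give the same information.

\emph{The information.} If $X_1$ is bounded, then $g_X$ is an average of $n$ i.i.d.\ uniformly Lipschitz functions. So $\E\sup_{t\le L}|g_X-g|\to0$, and the limit follows from the two theorems and Lemma \ref{lem:var}.

In general, let $X'$ be a coordinatewise truncation with $\E|X-X'|^2\le\eta^2n$, where $\eta<1$. The observation $M^{1/2}X+Z$ is the sum of $M^{1/2}X'+\sqrt{1-\eta}\,Z'$ and $M^{1/2}(X-X')+\sqrt\eta\,Z''$, with independent standard Gaussians $Z',Z''$. Data processing, subadditivity and concavity in the signal-to-noise ratio \cite{GSV} give
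\[
I_X(M)\le(1-\eta)^{-1}I_{X'}(M)+\tfrac12\|M\|\eta n .
\]
The same holds with $X$ and $X'$ exchanged, and for $n=1$. Letting $\eta\to0$ removes the truncation.

\emph{The lower bound on $\mathcal E_n$.} Take $K\ge\E X_1^2$. Let $f_n(r)=\cI(\Lambda+r)/n$ and $f=\lim f_n$. Since Gaussians maximize entropy, $f_n(r)-f_n(0)\le r\mathcal E_n/2$.

Let $\mu_r$ be $\mu$ shifted by $r$. By Lemma \ref{lem:var}, $g+\psi_{\mu_r}$ has a minimizer $t_r+r$ with $t_r\ge t_\mu(r+1/K)$. The concavity in $u$ used above shows that $\psi_{\mu_r}(t_r+r)=\psi_\mu(t_r)$. Thus $f(r)=g(t_r+r)+\psi_\mu(t_r)$, and so
\[
f(r)-f(0)\ge g(t_r+r)-g(t_r).
\]
As $r\to0$, every limit point of $t_r$ minimizes $g+\psi_\mu$. Hence $t_r\to t_*$, and $\liminf\mathcal E_n\ge2g'(t_*)$.

\emph{The upper bound on $\mathcal E_n$.} Now $U$ is Haar distributed, $X_1^2\le K$, and $\mu$ is not a point mass. By strict concavity in $u$, the supremum $\tilde\psi_\mu(t_*)=\psi_\mu(t_*)$ has a unique maximizer $\gamma_*\in[1/K,\infty]$. So $\tilde\psi_\mu$ is differentiable at $t_*$, and $t_*\ge t_\mu(1/K)>0$. Stationarity in $t$ and in $\gamma$ gives
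\begin{equation}\label{eq:fixed}
\mmse(t_*)=\frac1{t_*+\gamma_*}=\int\frac{\mu(d\lambda)}{\lambda+\gamma_*}.
\end{equation}
Since $\E V_i^4\le3K^2$, the sum rule gives $|m_i-m_j|\le6K^2|\nu_i-\nu_j|$. By continuity this holds for all diagonal $J\ge0$.

Fix $0<\lambda_0<\bar\lambda$ and a small $\eta>0$. Obtain $\Lambda'$ from $\Lambda$ by lowering its $\lceil\eta n\rceil$ largest entries to $\lambda_0$, and call this set of indices $S$. Define a diagonal matrix $W$ by
\[
w_j=0\ \text{ if }\lambda_j'<\lambda_0,\qquad w_j=1+\frac{\#\{i:\lambda_i'<\lambda_0\}}{|S|}\ \text{ if }j\in S,\qquad w_j=1\ \text{ otherwise}.
\]
For $0<r\le\eta\lambda_0/2$ put $\Lambda''=\Lambda'-rW\ge0$. Lowering eigenvalues increases the error, and $\cI$ is concave. Therefore
\[
\mathcal E_n\le\frac1n\sum_jw_jm_j(\Lambda')+6K^2\lambda_0\le\frac2{rn}\big(\cI(\Lambda')-\cI(\Lambda'')\big)+6K^2\lambda_0 .
\]

Let $\mu',\mu''$ be the empirical distributions of $\Lambda',\Lambda''$. Let $t\ge t_{\mu''}(1/K)$ minimize $g+\tilde\psi_{\mu''}$, and let $\gamma\in[1/K,\infty]$ attain $\tilde\psi_{\mu'}(t)$. By Theorem \ref{thm:haar} and Lemma \ref{lem:var},
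\[
\frac2n\big(\cI(\Lambda')-\cI(\Lambda'')\big)\le\frac1n\sum_j\log\frac{\lambda_j'+\gamma}{\lambda_j'-rw_j+\gamma}+o(1)\le r\int\frac{\mu'(d\lambda)}{\lambda+\gamma}+\frac{Cr^2}{\eta^2}+o(1)
\]
for small $r$. The last step uses that $W$ only moves weight to a larger eigenvalue. Let $n\to\infty$, then $r\to0$, then $\eta\to0$. By compactness and uniqueness, $(t,\gamma)\to(t_*,\gamma_*)$. Now \eqref{eq:fixed} gives $\limsup\mathcal E_n\le\mmse(t_*)+6K^2\lambda_0$, and $\lambda_0$ is arbitrary.
\end{proof}

\end{document}
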